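\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\kk}{\varkappa}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\Beta}{\mathrm{Beta}}

\begin{document}
\title{Geometric RSK for the beta polymer and spin Whittaker processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a geometric Robinson--Schensted--Knuth correspondence for the beta polymer. It is a birational bijection from arrays with entries in $(0,1)$ to sequences of interlacing vectors, and its local rule is the discrete Schwarzian KP equation. It sends independent beta random variables to the spin Whittaker process. We also prove a Greene type theorem, which expresses every entry of the output as a conditional probability for non-colliding random walks in the input environment. This answers two questions of Mucciconi and Petrov.

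On a second real domain, the same map gives an explicit Gibbsian joint law for non-colliding random walks in an i.i.d.\ beta environment. The beta polymer and the inverse-beta polymer sit at the two edges of the resulting array. The correspondence also extends to positive definite matrices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

This paper gives a Robinson--Schensted--Knuth (RSK) correspondence for random walks in a beta random environment, and uses it to compute the joint law of their multi-path probabilities.

\medskip

The geometric RSK correspondence \cite{Kir}, \cite{NY} explains the solvability of the log-gamma polymer \cite{Sep}, \cite{COSZ}, \cite{OSZ} and of the strict-weak gamma polymer \cite{OO}, \cite{CSS}. It places the partition function at the edge of an array whose entries are ratios of multi-path partition functions. The law of the array is a Whittaker process, and its density is a product of local factors. The resulting Gibbs property is the starting point for the study of these polymers as line ensembles \cite{BCD}, \cite{DW}.

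Two further solvable polymers lie above the gamma ones:
\begin{itemize}
\item The beta polymer of Barraquand and Corwin \cite{BC}. Its partition function is a quenched probability for a random walk whose jump probabilities are independent beta variables.
\item The inverse-beta polymer of Thiery and Le Doussal \cite{TLD}, which deforms the log-gamma polymer.
\end{itemize}
Both were solved by Bethe ansatz. To our knowledge, no RSK correspondence has been available for either of them.

Mucciconi and Petrov \cite{MP} found a candidate for the output of such a correspondence. From a variant of the spin $q$-Whittaker polynomials of \cite{BW} they obtained the \emph{spin Whittaker process}, a measure on interlacing arrays with one edge distributed as the beta polymer. In \cite[Sections 10.3 and 10.4]{MP} they asked two questions. Does geometric RSK lift to this level? Do the inner entries of the array describe interacting random walks in a beta environment?

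The theory of these functions has since gained inhomogeneous parameters \cite{BK}, \cite{Kor} and orthogonality relations \cite{Muc}. The sampling procedures of \cite{MP}, however, are randomized. Indeed, for generic spin weights the two sides of the Yang--Baxter equation cannot be matched term by term \cite{Pet}. We show that at the spin Whittaker level a deterministic correspondence nevertheless exists, and we answer both questions affirmatively.

\subsection{A geometric RSK correspondence}

The input is an array of numbers $B_{ij}\in(0,1)$, $i,j\ge1$. The output attaches to each $(i,j)$ a vector $z^{(i,j)}$ with $\min(i,j)$ entries. As in a growth diagram, $\nu=z^{(i,j)}$ is computed from $B_{ij}$ and from
\begin{equation}\label{eq:corners}
\kk=z^{(i-1,j-1)},\qquad \lambda=z^{(i-1,j)},\qquad \mu=z^{(i,j-1)}.
\end{equation}
The last entry of $\nu$ comes from one step of a beta polymer. The other entries are found one after another from
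\begin{equation}\label{eq:reflection}
\theta_c(\nu_c)\,\theta_c(\kk_c)=\theta_c(\lambda_c)\,\theta_c(\mu_c),
\qquad
\theta_c(x)=\frac{\nu_{c+1}-x}{x-\kk_{c-1}}.
\end{equation}
This is the discrete Schwarzian KP equation, also called the Schwarzian octahedron recurrence. We prove the following.
\begin{itemize}
\item (Theorem \ref{thm:main}) For every Young diagram, the rule is a birational bijection between its fillings by numbers in $(0,1)$ and interlacing vectors along its boundary. It sends independent beta variables, with parameters attached to rows, columns and diagonals, to a measure with an explicit local density.
\item (Corollary \ref{cor:sW}) For a rectangle and equal diagonal parameters, this measure is the spin Whittaker process.
\item (Theorem \ref{thm:unique}) No other parameter-free growth procedure produces these measures.
\item (Theorem \ref{thm:matrix}) The bijection and the density persist when numbers are replaced by positive definite matrices.
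\end{itemize}

\subsection{Non-colliding random walks}

Our second group of results describes the output in terms of the input.
\begin{itemize}
\item (Theorem \ref{thm:greene}) Run two families of non-colliding walks in the environment $B$, one on each side of the main diagonal, and condition their exit points to interlace. Then $z^{(i,j)}_c$ is the probability that the leftmost walk avoids the wall $i=0$.
\item (Theorem \ref{thm:iid}) Run $k$ non-colliding walks from adjacent sites in an i.i.d.\ beta environment, and require $k-1$ of them to end at the sites $1,\dots,k-1$. Consider the odds that the remaining walk ends to the right of this block rather than to the left. We find the joint density of these odds, for all $k$ and all starting points along a down-right path. It is a product of nearest neighbor factors.
\item (Section \ref{sec:marginals}) The edges of our arrays are beta and inverse-beta polymers. In particular, the beta polymer type model of \cite{CMP}, defined there by a recursion with state-dependent noise, has the law of a path sum with independent weights. For large spin the arrays converge to ratios of multi-path gamma polymer partition functions.
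\end{itemize}

Several ingredients come from earlier work. The method of following a product measure through local birational moves is that of \cite{OSZ}. Our sweep resembles column insertion, whose geometric form is the Burge correspondence of \cite{BOZ}. The diagonal parameters are modeled on \cite{BK}, \cite{Kor}. The Schwarzian KP equation, its reading as the Menelaus theorem, and its solution by intersections of subspaces belong to discrete integrable geometry \cite{KS}, \cite{Dol}; a solution by oriented dimers is given in \cite{ADM}. We have not seen this equation used as an RSK rule.

\subsection{Outline}

Section \ref{sec:fields} defines the measures. Section \ref{sec:rsk} constructs the correspondence and computes its output law. Section \ref{sec:greene} proves the Greene type theorem, and Section \ref{sec:iid} treats the i.i.d.\ environment. Section \ref{sec:marginals} discusses marginals and the gamma limit, and Section \ref{sec:matrix} the matrix extension. Section \ref{sec:further} lists what remains open.

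\subsection{Notation}

The law $\Beta(\alpha,\gamma)$ has density $x^{\alpha-1}(1-x)^{\gamma-1}/\mathrm B(\alpha,\gamma)$ on $(0,1)$. The symbol $\PP$ denotes quenched probabilities, for which the environment is fixed. In identities between measures, differentials stand for Lebesgue measures and Jacobians are taken in absolute value.

\section{Spin Whittaker fields}\label{sec:fields}

Here we define the measures that will appear as output, and compare them with those of \cite{MP}.

\subsection{Interlacing vectors}

Points $(i,j)\in\mathbb Z_{\ge0}^2$ are called \emph{vertices}. The line $i=0$ is the \emph{wall}, and the line $j=0$ is the \emph{floor}. The other vertices are called \emph{cells}. A cell is \emph{upper} if $j\ge i$, and \emph{lower} if $j<i$. We write $m=\min(i,j)$.

A vector $z^{(i,j)}=(z_c)_{c\ge0}$ has $m$ \emph{free} entries $z_1,\dots,z_m\in(0,1)$. Its other entries are \emph{frozen}:
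\begin{equation}\label{eq:frozen}
z_0=0,\qquad z_c=1\quad(j<c\le i),\qquad z_c=\infty\quad(c>i).
\end{equation}
We write $\lambda\prec\nu$ if $\nu_c<\lambda_c<\nu_{c+1}$ for all $c\ge1$, ignoring inequalities between two frozen entries.

A \emph{down-right path} $\varpi$ goes from the wall to the floor by steps $(1,0)$ and $(0,-1)$. The cells on or below it form a Young diagram $D(\varpi)$. Let $\mathcal Z_\varpi$ be the set of families $(z^v)_{v\in\varpi}$ such that $z^{v'}\prec z^v$ whenever $v'v$ is an edge of $\varpi$ with $v$ to the right of or above $v'$. Whenever a cell $(i,j)$ is singled out, we use the notation \eqref{eq:corners} and $\nu=z^{(i,j)}$.

\subsection{Weights}

Fix real parameters $(X_i)_{i\ge1}$, $(Y_j)_{j\ge1}$, $(S_d)_{d\in\mathbb Z}$. Put
\begin{equation}\label{eq:gamma}
\gamma_{ij}=\begin{cases}S_{j-i}-Y_j,& j\ge i,\\ S_{j-i}-X_i,& j<i.\end{cases}
\end{equation}
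The parameters are \emph{admissible} if $X_i+Y_j>0$ and $\gamma_{ij}>0$ for all cells. For two entries $x,x'$ let $[x,x']=|x-x'|$, except that $[x,x']=1$ if both are frozen or one is infinite.

\begin{definition}\label{def:weights}
At a vertex $(i,j)$ put $a_c=S_{c-i}$ and $b_c=S_{j-c}$. The vertex itself, the horizontal edge $(i-1,j)$--$(i,j)$, and the vertical edge $(i,j-1)$--$(i,j)$ have the respective weights
\begin{align*}
V_{ij}&=\prod_{c\ge0}[\nu_{c+1},\nu_c]^{1-a_c-b_c},\\
F_{ij}&=\prod_{c\ge0}[\lambda_c,\nu_c]^{a_c-X_i-1}\,[\nu_{c+1},\lambda_c]^{b_c+X_i-1},\\
G_{ij}&=\prod_{c\ge0}[\mu_c,\nu_c]^{b_c-Y_j-1}\,[\nu_{c+1},\mu_c]^{a_c+Y_j-1}.
\end{align*}
The function $W_\varpi$ on $\mathcal Z_\varpi$ is the product of the weights of all vertices and edges of $\varpi$.
\end{definition}

\subsection{Comparison with the spin Whittaker process}

We recall the definitions of \cite[Sections 7.3, 7.4 and 8.1]{MP}. Set
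\[
\mathcal A_{S,X}(u,v,w)=\frac{(1-v/w)^{S-X-1}(1-u/v)^{S+X-1}(1-u/w)^{1-2S}}{\mathrm B(S+X,S-X)}.
\]
For interlacing decreasing vectors $L',L$ with entries at least $1$, where $L$ has length $k$, let
\begin{align*}
\mathfrak f_X(L';L)&=\Bigl(\frac{\prod_c L_c}{\prod_c L'_c}\Bigr)^{-X}\prod_{c=1}^{k-1}\mathcal A_{S,X}(L_{c+1},L'_c,L_c),\\
\mathfrak g_Y(L';L)&=\Bigl(\frac{\prod_c L_c}{\prod_c L'_c}\Bigr)^{-Y}\frac{(1-L'_1/L_1)^{S-Y-1}}{\Gamma(S-Y)}\prod_{c=2}^{k}\mathcal A_{S,-Y}(L'_c,L_c,L'_{c-1}).
\end{align*}
In $\mathfrak f$ the vector $L'$ has length $k-1$. In $\mathfrak g$ it has length $k$, or it has length $k-1$ and is padded by $L'_k=1$.

Let $T\ge N$, $|X_i|,|Y_j|<S$ and $X_i+Y_j>0$. Let $\varpi$ be the path $(0,T)\to(N,T)\to(N,0)$, and attach a vector of length $\min(i,j)$ to each of its vertices. The \emph{spin Whittaker process} is the law of $(L^{(1,T)},\dots,L^{(N,T)})$ under the normalized measure
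\begin{equation}\label{eq:MP}
\prod_{i=1}^N\mathfrak f_{X_i}(L^{(i-1,T)};L^{(i,T)})\prod_{j=1}^T\mathfrak g_{Y_j}(L^{(N,j-1)};L^{(N,j)})\prod_{v,c}\frac{dL^v_c}{L^v_c}.
\end{equation}
Integrating the product of the $\mathfrak f$'s over $L^{(1,T)},\dots,L^{(N-1,T)}$ gives the \emph{spin Whittaker function} $\mathfrak f_{X_1,\dots,X_N}(L^{(N,T)})$.

\begin{lemma}\label{lem:match}
Let $S_d=S$ for all $d$. In the variables $z^v_c=1/L^v_c$, the measure \eqref{eq:MP} is a constant multiple of $W_\varpi\,dz$.
\end{lemma}

\begin{proof}
Let $\pi(\cdot)$ be the product of the free entries of a vector. Write each factor $1-L/L'$ as $(z-z')/z$ and collect powers. On the edges of $\varpi$ this gives
\[
\mathfrak f_{X_i}=\mathrm{const}\cdot\pi(\lambda)^{1-S}\pi(\nu)^{S}F_{ij}V_{ij},
\qquad
\mathfrak g_{Y_j}=\mathrm{const}\cdot\pi(\mu)^{S}\pi(\nu)^{1-S}G_{ij}V_{i,j-1}.
\]
Each cell of $\varpi$ thus receives its weight $V$ once. It also receives one factor $\pi(z^v)$, which turns $dz/z$ into $dz$.
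\end{proof}

\section{Geometric RSK from the Schwarzian octahedron recurrence}\label{sec:rsk}

\subsection{The local rule}

\begin{definition}\label{def:rule}
On the wall and on the floor all entries are frozen. At a cell $(i,j)$, compute $\nu$ from $\kk,\lambda,\mu$ and $B=B_{ij}$ in two stages.

\emph{Insertion.} Define $\nu_m$ by
\begin{align}
\nu_m&=B\mu_m+(1-B)\kk_{m-1}&&\text{if the cell is upper},\label{eq:up}\\
\frac1{1-\nu_m}&=\frac B{1-\lambda_m}+\frac{1-B}{1-\kk_{m-1}}&&\text{if the cell is lower}.\label{eq:low}
\end{align}

\emph{Reflections.} For $c=m-1,\dots,1$, define $\nu_c$ by \eqref{eq:reflection}.
\end{definition}

The reflection step says that $\nu_c=\sigma(\kk_c)$, where $\sigma$ is the M\"obius involution with
\begin{equation}\label{eq:sigma}
\lambda_c\longleftrightarrow\mu_c,\qquad \kk_{c-1}\longleftrightarrow\nu_{c+1}.
\end{equation}
It is therefore invariant under M\"obius changes of coordinate. An equivalent form is the multi-ratio equation
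\begin{equation}\label{eq:dskp}
(\kk_c-\kk_{c-1})(\lambda_c-\nu_c)(\nu_{c+1}-\mu_c)=(\lambda_c-\kk_{c-1})(\nu_{c+1}-\nu_c)(\kk_c-\mu_c).
\end{equation}
Indeed, each of the six points occurs once on each side, so \eqref{eq:dskp} is M\"obius invariant too. When $\kk_{c-1}=\infty$ and $\nu_{c+1}=0$, both equations read $\kk_c\nu_c=\lambda_c\mu_c$.

\begin{example}
If all $B_{ij}=\frac12$, then $z^{(1,1)}=(\frac12)$, $z^{(1,2)}=(\frac14)$, $z^{(2,1)}=(\frac13)$ and $z^{(2,2)}=(\frac18,\frac34)$.
\end{example}

\begin{theorem}\label{thm:main}
The rule is well defined for all $B_{ij}\in(0,1)$. For every down-right path $\varpi$, the map
\[
\Phi_\varpi\colon(0,1)^{D(\varpi)}\to\mathcal Z_\varpi,\qquad (B_{ij})\mapsto(z^v)_{v\in\varpi},
\]
is a birational diffeomorphism. For all values of the parameters, it satisfies
\begin{equation}\label{eq:main}
\prod_{(i,j)\in D(\varpi)}B_{ij}^{X_i+Y_j-1}(1-B_{ij})^{\gamma_{ij}-1}\,dB_{ij}=W_\varpi\,dz.
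\end{equation}
Hence, if the parameters are admissible and the $B_{ij}\sim\Beta(X_i+Y_j,\gamma_{ij})$ are independent, then $(z^v)_{v\in\varpi}$ has density $W_\varpi/\prod_{(i,j)\in D(\varpi)}\mathrm B(X_i+Y_j,\gamma_{ij})$.
\end{theorem}

The proof adds one cell at a time and rests on three lemmas.

\subsection{Adding a cell}

Fix a cell $(i,j)$ and the vectors $\lambda,\mu$. Abbreviate $X=X_i$, $Y=Y_j$, $B=B_{ij}$.

\begin{lemma}\label{lem:bij}
The local rule is a birational diffeomorphism from $\{\kk\colon\kk\prec\lambda,\ \kk\prec\mu\}\times(0,1)$ onto $\{\nu\colon\lambda\prec\nu,\ \mu\prec\nu\}$.
\end{lemma}

\begin{proof}
For $0\le c\le m-1$ let
\[
I_c=\{x\colon \lambda_c,\mu_c<x<\lambda_{c+1},\mu_{c+1}\}.
\]
The conditions on $\kk$ say that $\kk_c\in I_c$ for $1\le c\le m-1$. The conditions on $\nu$ say that $\nu_{c+1}\in I_c$ for $0\le c\le m-1$. Let $M_c$ be the set of tuples $(\kk_1,\dots,\kk_c,\nu_{c+1},\dots,\nu_m)$ whose entries lie in these intervals and satisfy $\kk_c<\nu_{c+1}$. Since $\kk_0=0$, the set $M_0$ is the target.

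In an upper cell $\lambda_m=\infty$, and $\nu_m$ runs over $(\kk_{m-1},\mu_m)$ as $B$ runs over $(0,1)$. In a lower cell $\mu_m=1>\lambda_m$, and $\nu_m$ runs over $(\kk_{m-1},\lambda_m)$. In both cases insertion is a bijection onto $M_{m-1}$.

Now fix all coordinates of $M_c$ except $\kk_c$. Then $\kk_{c-1}<\lambda_c,\mu_c<\nu_{c+1}$, and the fibers of $M_c$ and $M_{c-1}$ are
\[
\{\kk_c\colon\lambda_c,\mu_c<\kk_c<\nu_{c+1}\}
\qquad\text{and}\qquad
\{\nu_c\colon\kk_{c-1}<\nu_c<\lambda_c,\mu_c\}.
\]
The function $\theta_c$ is a decreasing bijection from $(\kk_{c-1},\nu_{c+1})$ onto $(0,\infty)$. So $\sigma$ is a decreasing involution of this interval which swaps $\lambda_c$ and $\mu_c$, and it maps the first fiber onto the second. Every step is a M\"obius map in the variable it changes, so the inverse is rational and smooth as well.
\end{proof}

By Definition \ref{def:weights}, the weights of the two corners through $\kk$ and through $\nu$ factor as
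\begin{equation}\label{eq:corner}
G_{i-1,j}V_{i-1,j-1}F_{i,j-1}=\prod_{c=1}^mK_c,
\qquad
F_{ij}V_{ij}G_{ij}=\prod_{c=0}^mK'_c,
\end{equation}
where, with $a=S_{c-i}$ and $b=S_{j-c}$,
\begin{align*}
K_c&=[\kk_c,\kk_{c-1}]^{1-a-b}\,[\kk_c,\mu_c]^{a-X-1}\,[\kk_{c-1},\mu_c]^{b+X-1}\,[\kk_c,\lambda_c]^{b-Y-1}\,[\kk_{c-1},\lambda_c]^{a+Y-1},\\
K'_c&=[\nu_c,\nu_{c+1}]^{1-a-b}\,[\nu_c,\lambda_c]^{a-X-1}\,[\nu_{c+1},\lambda_c]^{b+X-1}\,[\nu_c,\mu_c]^{b-Y-1}\,[\nu_{c+1},\mu_c]^{a+Y-1}.
\end{align*}
We also need the factor
\[
C_c=[\nu_{c+1},\kk_c]^{X+Y-1},
\]
which is carried along the sweep. Note that $C_0=\nu_1^{X+Y-1}=K'_0$.

\begin{lemma}\label{lem:refl}
For $1\le c\le m-1$, the substitution $\nu_c=\sigma(\kk_c)$ gives $K_cC_c\,d\kk_c=C_{c-1}K'_c\,d\nu_c$.
\end{lemma}

\begin{proof}
All brackets here are ordinary distances. By \eqref{eq:sigma}, applying $\sigma$ to every point in $K_cC_c$ produces $K'_cC_{c-1}$. With $J=|\sigma'|^{1/2}$, a M\"obius map satisfies
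\[
|\sigma(x)-\sigma(x')|=J(x)J(x')\,|x-x'|.
\]
In $K_cC_c$, the exponents of the brackets containing a given point sum to $-2$ for $\kk_c$, to $a+b-2$ for each of $\lambda_c,\mu_c$, and to $X+Y-1$ for each of $\kk_{c-1},\nu_{c+1}$. Since $\sigma$ is an involution,
\[
J(\lambda_c)J(\mu_c)=J(\kk_{c-1})J(\nu_{c+1})=1.
\]
Thus $K'_cC_{c-1}=J(\kk_c)^{-2}K_cC_c$, while $d\nu_c=J(\kk_c)^2\,d\kk_c$.
\end{proof}

\begin{lemma}\label{lem:ins}
The insertion step gives $K_m\,B^{X+Y-1}(1-B)^{\gamma_{ij}-1}\,dB=C_{m-1}K'_m\,d\nu_m$.
\end{lemma}

\begin{proof}
In this proof write $\kk,\lambda,\mu,\nu$ for $\kk_{m-1},\lambda_m,\mu_m,\nu_m$, and $a,b$ for $a_m,b_m$.

In an upper cell $\kk_m=\lambda_m=\nu_{m+1}=\infty$ and $\gamma_{ij}=b-Y$. So $K_m=(\mu-\kk)^{b+X-1}$ and $K'_m=(\mu-\nu)^{b-Y-1}$. The claim follows from $B=(\nu-\kk)/(\mu-\kk)$.

In a lower cell $\kk_m=\mu_m=\nu_{m+1}=1$ and $\gamma_{ij}=a-X$. So
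\begin{align*}
K_m&=(1-\kk)^{X-a}(1-\lambda)^{b-Y-1}(\lambda-\kk)^{a+Y-1},\\
K'_m&=(1-\nu)^{-a-Y}(\lambda-\nu)^{a-X-1}(1-\lambda)^{b+X-1}.
\end{align*}
The claim follows by substituting
\begin{equation}\label{eq:lowsub}
B=\frac{(\nu-\kk)(1-\lambda)}{(\lambda-\kk)(1-\nu)},\quad
1-B=\frac{(\lambda-\nu)(1-\kk)}{(\lambda-\kk)(1-\nu)},\quad
dB=\frac{(1-\lambda)(1-\kk)}{(\lambda-\kk)(1-\nu)^2}\,d\nu,
\end{equation}
which come from \eqref{eq:low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $D(\varpi)$ is empty, then $\mathcal Z_\varpi$ is a point and $W_\varpi=1$. Adding a cell $(i,j)$ replaces the corner $\lambda,\kk,\mu$ of the path by $\lambda,\nu,\mu$. Lemma \ref{lem:bij} shows that the map remains a birational diffeomorphism. Apply Lemma \ref{lem:ins}, and then Lemma \ref{lem:refl} for $c=m-1,\dots,1$. This yields
\[
K_1\cdots K_m\,B^{X+Y-1}(1-B)^{\gamma_{ij}-1}\,dB\,d\kk=C_0K'_1\cdots K'_m\,d\nu.
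\]
By \eqref{eq:corner} and $C_0=K'_0$, identity \eqref{eq:main} passes to the new path.
\end{proof}

\subsection{Spin Whittaker processes}

\begin{corollary}\label{cor:sW}
Let $|X_i|,|Y_j|<S$ and $X_i+Y_j>0$. Let the $B_{ij}$ be independent, with
\[
B_{ij}\sim\Beta(X_i+Y_j,S-Y_j)\quad(j\ge i),\qquad B_{ij}\sim\Beta(X_i+Y_j,S-X_i)\quad(j<i),
\]
and put $L^{(i,j)}_c=1/z^{(i,j)}_c$. For $T\ge N$, the array $(L^{(1,T)},\dots,L^{(N,T)})$ is the spin Whittaker process. Moreover, $(L^{(N,T)})_{T\ge N}$ is a Markov chain in its own filtration, with transition kernel
\[
\mathrm{const}\cdot\frac{\mathfrak f_{X_1,\dots,X_N}(L')}{\mathfrak f_{X_1,\dots,X_N}(L)}\,\mathfrak g_{Y_{T+1}}(L;L')\prod_{c=1}^N\frac{dL'_c}{L'_c}.
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main} and Lemma \ref{lem:match}, the vectors on the boundary of the rectangle have the law \eqref{eq:MP}. Integrate out $L^{(1,T)},\dots,L^{(N-1,T)}$ to get the joint density of $(L^{(N,j)})_{j\le T}$. The kernel is the ratio of these densities for $T+1$ and $T$.
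\end{proof}

\subsection{Uniqueness}

The rule of Definition \ref{def:rule} does not involve the parameters. Together with the output law, this determines it.

\begin{theorem}\label{thm:unique}
For each cell let $\tilde z^{(i,j)}$ be a Borel function of $(B_{st})_{s\le i,\,t\le j}$ which does not depend on the parameters. Suppose that $(\tilde z^v)_{v\in\varpi}$ has the law of Theorem \ref{thm:main} for every $\varpi$ and all admissible parameters. Then $\tilde z=z$ almost everywhere.
\end{theorem}

\begin{proof}
We use induction on $i+j$. Let $\varpi$ bound the rectangle with corner $(i,j)$, and put $\tau(B)=\Phi_\varpi^{-1}((\tilde z^v)_{v\in\varpi})$. The map $\tau$ preserves each of the admissible product beta laws.

Raising $S_d$ by $1$ multiplies such a law by a constant times
\[
f_d=\prod_{(s,t)\in D(\varpi),\ t-s=d}(1-B_{st}).
\]
Invariance of the new law gives $\mathbb E[f_d\cdot(f_d\circ\tau)]=\mathbb E f_d^2$. Invariance of the old law gives $\mathbb E(f_d\circ\tau)^2=\mathbb Ef_d^2$. Hence $f_d\circ\tau=f_d$ almost everywhere.

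Let $\varpi'$ be the path with the cell $(i,j)$ removed. By induction, the outputs of $B$ and $\tau(B)$ agree along $\varpi'$, except possibly for the vector $\kk$ at $(i-1,j-1)$. Take $d=c-i$ with $1\le c\le m-1$. This diagonal misses $(i,j)$, so by \eqref{eq:main} the product $f_d$ is the factor gained by $W_{\varpi'}$ when $S_d$ is raised by $1$. The part of this factor involving $\kk$ comes from $K_c$ alone, and equals
\[
\frac{(\kk_c-\mu_c)(\lambda_c-\kk_{c-1})}{\kk_c-\kk_{c-1}}.
\]
This is strictly increasing in $\kk_c$. Starting from $\kk_0=0$, we conclude that the two vectors $\kk$ coincide. So $\tau(B)$ and $B$ agree off the cell $(i,j)$, and the equality $f_{j-i}\circ\tau=f_{j-i}$ shows that they agree there too.
\end{proof}

\section{Higher polymer interpretation}\label{sec:greene}

In this section we express every entry of the output through the input.

\subsection{Interlacing random walks}

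\begin{definition}\label{def:walks}
Fix an environment $(B_{st})$.
\begin{itemize}
\item An \emph{upper walk} moves from an upper cell $(s,t)$ to $(s,t-1)$ with probability $B_{st}$, and to $(s-1,t-1)$ otherwise. It stops at a vertex $(l,l-1)$, where it gets the label $l\ge1$, or at the wall, where it gets the label $0$.
\item A \emph{lower walk} moves from a lower cell $(s,t)$ to $(s-1,t)$ with probability $B_{st}$, and to $(s-1,t-1)$ otherwise. It stops at a vertex $(r,r)$, where it gets the label $r$, or at the floor, where it gets the label $0$.
\end{itemize}
Given a cell $(i,j)$ and $1\le c\le m$, put $n=\min(i,j+1)$. Start independent upper walks at $(a,j)$ for $c\le a\le n$, and independent lower walks at $(i,b)$ for $c\le b\le n-1$. Call their labels $l_a$ and $r_b$. Let $\mathcal I^{(i,j)}_c$ be the event that no two walks of the same kind meet and that
\[
l_c\le r_c<l_{c+1}\le r_{c+1}<\dots\le r_{n-1}<l_n.
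\]
\end{definition}

This event has positive probability, since it occurs when no walk takes a diagonal step.

\begin{theorem}\label{thm:greene}
For all $B_{st}\in(0,1)$ and $1\le c\le\min(i,j)$ we have
\[
z^{(i,j)}_c=\PP\bigl(l_c\ge1\bigm|\mathcal I^{(i,j)}_c\bigr).
\]
\end{theorem}

For $c=i\le j$ there is a single walk and no conditioning, and $z_i^{(i,j)}$ is the beta polymer of \cite{BC}. By Corollary \ref{cor:sW}, the theorem realizes all entries of the spin Whittaker process jointly, as reciprocals of quenched probabilities in one environment.

\subsection{Solution by intersections of subspaces}

We work over the field of rational functions in the $B_{st}$. Put
\begin{equation}\label{eq:beta}
\beta_{st}=B_{st}\quad(t\ge s),\qquad \beta_{st}=-\frac{B_{st}}{1-B_{st}}\quad(t<s).
\end{equation}
The $\beta_{st}$ are again independent indeterminates. Consider the affine space of finitely supported sequences $(x_0,x_1,\dots)$ with sum $1$, and let $\be_0,\be_1,\dots$ be the unit vectors. Define points of this space by
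\begin{equation}\label{eq:points}
\bp(0,t)=\be_0,\qquad\bp(s,0)=\be_s,\qquad
\bp(s,t)=\beta_{st}\,\bp(s,t-1)+(1-\beta_{st})\,\bp(s-1,t-1).
\end{equation}
The point $\bp(s,t)$ is supported on $[\max(s-t,0),s]$, and its two extreme coordinates are nonzero.

For $0\le c\le\min(i,j+1)$ put $k=i-c+1$, and let $A^{(i,j)}_c$ be the affine span of the $k$ points $\bp(c,j),\dots,\bp(i,j)$.

\begin{lemma}\label{lem:nondeg}
The functions $x_1,\dots,x_{k-1}$ are affine coordinates on $A^{(i,j)}_c$. Let $\bq^{(i,j)}_c$ be their origin. If $c\ge1$, then $x_k(\bq^{(i,j)}_c)\ne0$.
\end{lemma}

\begin{proof}
For $c=0$ the space is the span of $\be_0,\dots,\be_i$, and the origin is $\be_0$. For $c\ge1$, the two claims say that the determinants $\det[1,x_1,\dots,x_{k-1}]$ and $\det[x_1,\dots,x_k]$, with rows evaluated at the $k$ points, are nonzero. These are polynomials in $\beta$. Specialize $\beta_{st}=0$ for $t<c$ and $\beta_{st}=1$ for $t\ge c$. Then the points become $\be_1,\dots,\be_k$, and both determinants equal $\pm1$.
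\end{proof}

Define
\[
\zeta^{(i,j)}_c=1-x_0(\bq^{(i,j)}_c).
\]
Then $\zeta_0^{(i,j)}=0$, and $\zeta^{(i,j)}_{j+1}=1$ for $j<i$, in agreement with \eqref{eq:frozen}. We will show that $\zeta=z$.

\begin{lemma}\label{lem:menelaus}
The functions $\zeta$ satisfy \eqref{eq:dskp} for $1\le c\le m-1$.
\end{lemma}

\begin{proof}
Use the names $\kk,\lambda,\mu,\nu$ for the values of $\zeta$. Put $k=i-c+1$ and $\phi=x_{k-1}$. By Lemma \ref{lem:nondeg}, the three points
\[
\bq_\kk=\bq^{(i-1,j-1)}_c,\qquad\bq_\lambda=\bq^{(i-1,j)}_c,\qquad\bq_\nu=\bq^{(i,j)}_{c+1}
\]
lie in $E=\{x_1=\dots=x_{k-2}=0\}$ and have nonzero values $\phi_\kk,\phi_\lambda,\phi_\nu$ of $\phi$. By the same lemma, each of
\[
A^{(i-1,j-1)}_{c-1}\cap E,\qquad A^{(i,j)}_c\cap E,\qquad A^{(i,j-1)}_c\cap E
\]
is a line with affine coordinate $\phi$. At the points of these lines where $\phi=0$, the function $1-x_0$ equals $\kk_{c-1}$, $\nu_c$ and $\mu_c$, respectively.

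By \eqref{eq:points}, the first line contains $\bq_\kk$ and $\bq_\lambda$, the second contains $\bq_\lambda$ and $\bq_\nu$, and the third contains $\bq_\nu$ and $\bq_\kk$. On each line $1-x_0$ is an affine function of $\phi$. Hence
\begin{gather*}
\phi_\lambda(\kk_c-\kk_{c-1})=\phi_\kk(\lambda_c-\kk_{c-1}),\qquad
\phi_\nu(\lambda_c-\nu_c)=\phi_\lambda(\nu_{c+1}-\nu_c),\\
\phi_\kk(\nu_{c+1}-\mu_c)=\phi_\nu(\kk_c-\mu_c).
\end{gather*}
Multiply the three relations and cancel $\phi_\kk\phi_\lambda\phi_\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:greene}}

We use the Lindstr\"om--Gessel--Viennot lemma \cite{GV} in the following form. Take walks of one kind with increasing starting points, and take increasing labels. The determinant of the matrix of one-walk label probabilities is the probability that independent walks do not meet and receive these labels. To treat the wall or the floor as a single endpoint, continue the walks along it to $(0,0)$.

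\begin{lemma}\label{lem:prob}
For $1\le c\le m$ we have $\zeta^{(i,j)}_c=\PP(l_c\ge1\mid\mathcal I^{(i,j)}_c)$.
\end{lemma}

\begin{proof}
The points $\be_0,\bp(i,0),\dots,\bp(i,i-1)$ form a basis of the linear span of $\be_0,\dots,\be_i$. For $0\le b\le i-1$ define a linear functional $h_b$ on this span by
\[
h_b(\be_0)=0,\qquad h_b(\bp(i,t))=\mathbf 1_{t\ge b}\quad(0\le t\le i-1).
\]
On the affine space we have $h_0=1-x_0$. The two systems $x_1=\dots=x_{i-c}=0$ and $h_c=\dots=h_{i-1}=0$ both define the span of $\be_0,\bp(i,0),\dots,\bp(i,c-1)$. So $h_c,\dots,h_{i-1}$ vanish at $\bq^{(i,j)}_c$.

\smallskip
\noindent\textbf{Step 1. The values of $h_b$.}
Let $0\le t<s\le i$. Let $u(s,t)$ be the probability that the lower walk from $(i,b)$, continued along the floor, reaches column $s$ at height at most $t$. At a lower cell $(s,t)$, one step of the walk gives
\[
u(s-1,t-1)=B_{st}\,u(s,t-1)+(1-B_{st})\,u(s,t).
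\]
By \eqref{eq:beta} and \eqref{eq:points}, the points $\bp$ obey the same relation. Since $u(i,t)=\mathbf 1_{t\ge b}$, downward induction on $s$ gives $h_b(\bp(s,t))=u(s,t)$. In particular,
\begin{equation}\label{eq:hvalues}
h_b(\bp(l,l-1))=\PP(r_b<l),\qquad h_b(\bp(a,j))=1\quad\text{if }b\le j<a\le i.
\end{equation}
For $a\le n$, the recursion \eqref{eq:points} in upper cells shows that $\bp(a,j)$ is the average of $\bp(l_a,l_a-1)$, which we read as $\be_0$ if $l_a=0$. Therefore
\begin{equation}\label{eq:H}
h_b(\bp(a,j))=\sum_{l,r}\PP(l_a=l)\,\mathbf 1_{l>r}\,\PP(r_b=r),\qquad a\le n.
\end{equation}
For $b=0$ this holds with $r_0=0$.

\smallskip
\noindent\textbf{Step 2. A ratio of determinants.}
Write $\bq^{(i,j)}_c$ as an affine combination of $\bp(c,j),\dots,\bp(i,j)$. Replace each $\bp(a,j)$ with $a>n$ by $\bp(n,j)$. Such terms occur only when $n=j+1$, so by \eqref{eq:hvalues} the values of $h_0,h_c,\dots,h_{n-1}$ do not change. We get a point in the affine span of $\bp(c,j),\dots,\bp(n,j)$ at which $h_0=\zeta^{(i,j)}_c$ and $h_c=\dots=h_{n-1}=0$. By Cramer's rule,
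\begin{equation}\label{eq:cramer}
\zeta^{(i,j)}_c\,\det[1,h_c,\dots,h_{n-1}]=\det[h_0,h_c,\dots,h_{n-1}],
\end{equation}
with rows evaluated at $\bp(a,j)$, $c\le a\le n$.

\smallskip
\noindent\textbf{Step 3. Expansion over labels.}
Insert \eqref{eq:H} into \eqref{eq:cramer}. The first column is $\PP(l_a>\epsilon)$, with $\epsilon=-1$ on the left and $\epsilon=0$ on the right. Apply the Cauchy--Binet formula in $l$ and in $r$, and then the Lindstr\"om--Gessel--Viennot lemma. Each determinant becomes a sum over $l_c<\dots<l_n$ and $r_c<\dots<r_{n-1}$. The summand is the probability that both families are non-colliding with these labels, multiplied by
\[
\det[\mathbf 1_{l_a>r_{b-1}}]_{a,b=c}^n,\qquad r_{c-1}:=\epsilon.
\]
The columns of this matrix are nested indicator vectors. Its determinant is $1$ if $\epsilon<l_c\le r_c<\dots\le r_{n-1}<l_n$, and is $0$ otherwise. So the two determinants in \eqref{eq:cramer} are $\PP(\mathcal I^{(i,j)}_c)$ and $\PP(\mathcal I^{(i,j)}_c,\ l_c\ge1)$.
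\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:greene}]
We check that $\zeta$ obeys Definition \ref{def:rule}. In an upper cell $\bq^{(i,j)}_i=\bp(i,j)$, so \eqref{eq:up} follows from \eqref{eq:points}.

In a lower cell take $c=j$. Then $l_{j+1}=j+1$, so $\mathcal I^{(i,j)}_j=\{l_j\le r_j\}$. For the upper walk from $(j,j)$ we have $\PP(l_j\le r)=\prod_{t=r+1}^j(1-B_{tt})$. Lemma \ref{lem:prob} gives
\[
\frac1{1-\zeta^{(i,j)}_j}=\frac{\PP(l_j\le r_j)}{\PP(l_j=0)}=\sum_r\PP(r_j=r)\prod_{t=1}^r\frac1{1-B_{tt}},
\]
where the lower walk starts at $(i,j)$. The equality of the outer terms also holds for $i=j$ and for $j=0$. Conditioning on the first step of the lower walk yields \eqref{eq:low}.

By Lemma \ref{lem:menelaus}, $\zeta$ also satisfies \eqref{eq:dskp}. That equation is linear in $\nu_c$. At the values of $z$, the coefficient of $\nu_c$ is nonzero, because
\[
\kk_c-\kk_{c-1}>\lambda_c-\kk_{c-1}>0,\qquad \nu_{c+1}-\mu_c>\kk_c-\mu_c>0.
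\]
Induction on $i+j$, and on decreasing $c$ within a cell, gives $\zeta=z$ as rational functions. Now apply Lemma \ref{lem:prob}. Both sides of the resulting identity are continuous for $B_{st}\in(0,1)$, so it holds at every such point.
\end{proof}

\section{Non-colliding walks in a beta environment}\label{sec:iid}

The environment of Definition \ref{def:walks} changes its rule at the main diagonal. Here we treat the usual random walk in a beta environment, for which the rule is the same everywhere. It corresponds to taking all $\beta_{st}$ in \eqref{eq:beta} from $(0,1)$, so that $B_{st}<0$ in the lower cells.

\subsection{The array of odds}

Fix $\beta_{st}\in(0,1)$ for all cells. A walk moves from $(s,t)$ to $(s,t-1)$ with probability $\beta_{st}$, and to $(s-1,t-1)$ otherwise. It gets the label $b\ge1$ if it ends at $(b,0)$, and the label $0$ if it hits the wall. Thus $\bp(s,t)$ is the law of the label of the walk from $(s,t)$.

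\begin{definition}
For $1\le c\le m$ and $k=i-c+1$, start $k$ independent walks at $(c,j),\dots,(i,j)$. Put
\begin{align*}
P^+&=\PP(\text{the walks do not meet, and their labels are }1,\dots,k-1,b\text{ for some }b\ge k),\\
P^-&=\PP(\text{the walks do not meet, and their labels are }0,1,\dots,k-1).
\end{align*}
Define $y^{(i,j)}_c=P^+/P^-$. The frozen values are
\[
y_0=0,\qquad y_c=\infty\quad(j<c\le i),\qquad y_c=1\quad(c>i).
\]
\end{definition}

By Cramer's rule and the Lindstr\"om--Gessel--Viennot lemma, the following identity of rational functions holds:
\begin{equation}\label{eq:odds}
\frac{z^{(i,j)}_c}{1-z^{(i,j)}_c}=\frac{\det[\sum_{b\ge k}x_b,x_1,\dots,x_{k-1}]}{\det[x_0,x_1,\dots,x_{k-1}]}=(-1)^{i-c}\,y^{(i,j)}_c.
\end{equation}
Here we used $z=\zeta$, and the rows are evaluated at $\bp(c,j),\dots,\bp(i,j)$.

Now let $\kk,\lambda,\mu,\nu$ denote the vectors $y$ around $(i,j)$. Give the horizontal and the vertical edge ending at $(i,j)$ the weights
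\begin{equation}\label{eq:tilde}
\widetilde F_{ij}=\prod_{c\ge0}\frac{(\nu_{c+1}-\lambda_c)^{S+X_i-1}}{(\lambda_c+\nu_c)^{S+X_i}},
\qquad
\widetilde G_{ij}=\prod_{c\ge0}\frac{(\mu_c-\nu_c)^{S-Y_j-1}}{(\nu_{c+1}+\mu_c)^{S-Y_j}}.
\end{equation}
As before, a sum or difference is omitted if both of its entries are frozen or one is infinite. Let $\mathcal Y_\varpi$ be the set of families $(y^v)_{v\in\varpi}$ with positive free entries for which all remaining differences along $\varpi$ are positive.

\begin{theorem}\label{thm:iid}
For every down-right path $\varpi$, the map $\beta\mapsto(y^v)_{v\in\varpi}$ is a birational diffeomorphism from $(0,1)^{D(\varpi)}$ onto $\mathcal Y_\varpi$. If the $\beta_{ij}\sim\Beta(X_i+Y_j,S-Y_j)$ are independent, then $(y^v)_{v\in\varpi}$ has Lebesgue density
\[
\frac{\prod_{\textnormal{horizontal edges of }\varpi}\widetilde F_{ij}\ \prod_{\textnormal{vertical edges of }\varpi}\widetilde G_{ij}}{\prod_{(i,j)\in D(\varpi)}\mathrm B(X_i+Y_j,S-Y_j)}.
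\]
\end{theorem}

The choice $X_i=\alpha$, $Y_j=0$, $S=\gamma$ gives the i.i.d.\ $\Beta(\alpha,\gamma)$ environment, for any $\alpha,\gamma>0$.

\subsection{Proof of Theorem \ref{thm:iid}}

Rewrite Definition \ref{def:rule} in the coordinate $w=z/(1-z)$, with the input \eqref{eq:beta}. The frozen values $0,1,\infty$ become $0,\infty,-1$, and the reflection step keeps its form. We show that this recursion is well defined for $\beta_{st}\in(0,1)$, and that $w^{(i,j)}_c$ has the sign $(-1)^{i-c}$. By \eqref{eq:odds} and continuity it then computes $y=|w|$.

With these signs, \eqref{eq:tilde} coincides with $F_{ij}$ and $G_{ij}$ of Definition \ref{def:weights}, evaluated at $w$ with $a_c=1-S$ and $b_c=S$. The vertex weights equal $1$. So \eqref{eq:corner} holds, and it suffices to establish the analogues of Lemmas \ref{lem:bij}, \ref{lem:refl} and \ref{lem:ins}.

Below, the letters $\kk,\lambda,\mu,\nu$ denote absolute values. The constraints of $\mathcal Y_\varpi$ say that $\kk_c$ and $\nu_{c+1}$ lie in $(\lambda_c,\mu_{c+1})$. Define the sets $M_c$ as in Lemma \ref{lem:bij}, using these intervals.

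\smallskip
\noindent\textbf{Insertion.}
Drop the indices as in Lemma \ref{lem:ins}, and write $\beta=\beta_{ij}$. In an upper cell, \eqref{eq:up} becomes
\[
\beta=\frac{(\nu-\kk)(1+\mu)}{(\mu-\kk)(1+\nu)},\quad
1-\beta=\frac{(\mu-\nu)(1+\kk)}{(\mu-\kk)(1+\nu)},\quad
d\beta=\frac{(1+\mu)(1+\kk)}{(\mu-\kk)(1+\nu)^2}\,d\nu,
\]
while
\[
K_m=\frac{(\mu-\kk)^{S+X-1}}{(1+\kk)^{S-Y}(1+\mu)^{S+X}},\qquad
K'_m=\frac{(\mu-\nu)^{S-Y-1}}{(1+\mu)^{S-Y}(1+\nu)^{S+X}}.
\]
If $j=i$, then $\mu=\infty$ and all factors containing $\mu$ are dropped.

In a lower cell $\mu=\infty$, and \eqref{eq:low} becomes $\nu=(\beta\lambda+\kk)/(1-\beta)$. Thus
\[
\beta=\frac{\nu-\kk}{\nu+\lambda},\qquad 1-\beta=\frac{\lambda+\kk}{\nu+\lambda},\qquad d\beta=\frac{\lambda+\kk}{(\nu+\lambda)^2}\,d\nu,
\]
while $K_m=(\lambda+\kk)^{Y-S}$ and $K'_m=(\lambda+\nu)^{-S-X}$.

In both cases the new entry has the required sign, and $\nu$ runs over $(\kk,\mu)$ as $\beta$ runs over $(0,1)$. So insertion is a bijection onto $M_{m-1}$. Substitution gives
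\[
K_m\,\beta^{X+Y-1}(1-\beta)^{S-Y-1}\,d\beta=C_{m-1}K'_m\,d\nu.
\]

\smallskip
\noindent\textbf{Reflections.}
Up to a common sign, the four points defining $\sigma$ are
\[
-\nu_{c+1}<-\lambda_c<\kk_{c-1}<\mu_c.
\]
The function $\theta(x)=(-\nu_{c+1}-x)/(x-\kk_{c-1})$ maps the interval $(-\nu_{c+1},-\lambda_c)$ onto $(0,\theta(-\lambda_c))$. It maps $(\kk_{c-1},\mu_c)$ onto $(-\infty,\theta(\mu_c))$, where $\theta(\mu_c)<0$. By \eqref{eq:reflection}, $\sigma$ maps the first of these intervals onto the second. So the new entry has the required sign, and the step is a bijection from $M_c$ onto $M_{c-1}$.

The proof of Lemma \ref{lem:refl} does not use the order of the points, so that lemma applies unchanged. The induction in the proof of Theorem \ref{thm:main} now gives the result.\qed

\begin{remark}[Gibbs property]
Fix $T$, and consider the curves $\mathcal L_k(i)=\log y^{(i,T)}_{i-k+1}$. The curve $\mathcal L_1$ is the logit of the quenched probability that a single walk avoids the wall. Up to exponentials of linear functions, their weight in \eqref{eq:tilde} is the product over $i$ and $k$ of
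\[
\bigl(1-e^{\mathcal L_k(i-1)-\mathcal L_k(i)}\bigr)^{S+X_i-1}\bigl(1+e^{\mathcal L_k(i)-\mathcal L_{k-1}(i-1)}\bigr)^{-S-X_i}.
\]
The first factor is a random walk step, and the second is a soft repulsion from the preceding curve. This is the beta counterpart of the log-gamma line ensemble.
\end{remark}

\section{Marginals and reduction to gamma polymers}\label{sec:marginals}

\subsection{Inverse-beta polymers}

The last entries of our vectors in upper cells are beta polymers. We now identify the first entries. Set
\[
\mathsf Z_p(j,t;B)=\sum_{j\ge t_1\ge\dots\ge t_p\ge t_{p+1}=t}\ \prod_{a=1}^p\Bigl((1-B_{a,t_a})\prod_{s=t_{a+1}}^{t_a}B_{as}^{-1}\Bigr),\qquad \mathsf Z_0=1.
\]
This is a sum over down-right lattice paths which leave the wall at height at most $j$ and end at $(p,t)$. A horizontal step into a cell has weight $B^{-1}-1$, and a vertical step has weight $B^{-1}$. These are the weights of the inverse-beta polymer \cite{TLD}.

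\begin{proposition}\label{prop:edge}
Let $Z^{\mathrm{up}}_p=\mathsf Z_p(j,p;B)$ and $Z^{\mathrm{low}}_p=\mathsf Z_p(i,p+1;B^{\top})$, where $B^\top$ is the transposed array. Then
\[
\frac1{y^{(i,j)}_1}=\mathsf Z_i(j,1;\beta),
\qquad
\frac1{z^{(i,j)}_1}=1+\sum_{p=1}^mZ^{\mathrm{up}}_p\bigl(Z^{\mathrm{low}}_{p-1}+Z^{\mathrm{low}}_p\bigr).
\]
\end{proposition}

\begin{proof}
For $c=1$, the probability $P^+$ is the product of all $\beta_{st}$ in the rectangle. In $P^-$, the walk from $(a,j)$ takes exactly one diagonal step, say from the row $t_a$. The walks do not meet exactly when $t_1\ge\dots\ge t_i$. In column $a$ they then take a diagonal step from row $t_a$, and vertical steps from the rows above $t_a$ and below $t_{a+1}$, where $t_{i+1}=1$. Dividing by $P^+$ gives the first formula.

For the second formula use Theorem \ref{thm:greene}. On $\mathcal I^{(i,j)}_1$ we have $l_a\in\{a-1,a\}$ and $r_b\in\{b-1,b\}$. The labels taking the smaller value form an initial segment of the sequence $l_1,r_1,l_2,r_2,\dots$.

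The segment is empty exactly when $l_1\ge1$. The probability of that case is the product of all $B_{st}$ in the rectangle. Otherwise the segment contains $p\ge1$ upper labels and $p-1$ or $p$ lower labels. The computation of the previous paragraph shows that, relative to this product, the upper walks contribute $Z_p^{\mathrm{up}}$ and the lower walks contribute $Z_{p-1}^{\mathrm{low}}$ or $Z_p^{\mathrm{low}}$.
\end{proof}

In \cite[Section 8.3]{MP}, the largest entries of the spin Whittaker process are matched in law with the model of \cite{CMP}. By Corollary \ref{cor:sW} and Proposition \ref{prop:edge}, for $j\ge i$ the value of that model at $(i,j)$ is distributed as a wall-to-floor partition function with independent inverse-beta weights.

\subsection{Large spin limit}

Let $g_{st}>0$. Consider families of $k$ disjoint paths from $(i-k+1,j),\dots,(i,j)$ to $(1,0),\dots,(k,0)$, with steps $(0,-1)$ and $(-1,-1)$. A vertical step from $(s,t)$ has weight $g_{st}$, and a diagonal step has weight $1$. Let $\tau^{(i,j)}_k$ be the total weight of these families, with $\tau_0^{(i,j)}=1$. These are the multi-path partition functions of the strict-weak polymer, which geometric RSK relates to Whittaker measures \cite{OO}.

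\begin{proposition}\label{prop:limit}
If $B_{st}=\varepsilon g_{st}$ and $k=i-c+1$, then
\[
\lim_{\varepsilon\to0}\varepsilon^{-(i+j+1-2c)}z^{(i,j)}_c=\tau^{(i,j)}_k/\tau^{(i,j)}_{k-1},
\]
locally uniformly in $g$. Consequently, as $S\to\infty$ in Corollary \ref{cor:sW}, the variables $S^{i+j+1-2c}/L^{(i,j)}_c$ converge jointly in law to these ratios, with independent gamma weights $g_{st}$ of shape $X_s+Y_t$.
\end{proposition}

\begin{proof}
We use \eqref{eq:odds}, regarding $P^\pm$ as polynomials in $\beta$. By \eqref{eq:beta}, $\beta_{st}=\pm\varepsilon g_{st}(1+O(\varepsilon))$, with a sign depending only on $t-s$. A path with given endpoints takes one vertical step from each diagonal in a fixed range. So its sign and its order in $\varepsilon$ depend only on the endpoints.

The leading terms of $P^+$ have $b=k$. In the leading terms of $P^-$, the leftmost walk takes only diagonal steps, and it does not obstruct the others. Hence
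\[
P^+=\pm\varepsilon^{k(j-c+1)}\bigl(\tau_k^{(i,j)}+O(\varepsilon)\bigr),\qquad
P^-=\pm\varepsilon^{(k-1)(j-c)}\bigl(\tau_{k-1}^{(i,j)}+O(\varepsilon)\bigr).
\]
The exponents differ by $i+j+1-2c\ge1$, and the overall sign is fixed by $z^{(i,j)}_c\in(0,1)$. The last claim follows because $SB_{st}$ converges in law to a gamma variable of shape $X_s+Y_t$.
\end{proof}

\section{Extension to positive definite matrices}\label{sec:matrix}

Matrix versions of Whittaker processes were introduced in \cite{ABO}. Here we show that our correspondence has a matrix version too.

In this section all entries are real symmetric $n\times n$ matrices. We write $x<x'$ if $x'-x$ is positive definite, and we put $|x|=|\det x|$ and $\rho=(n+1)/2$. The frozen value $1$ is the identity matrix. We use the following standard facts \cite{Bha}, \cite{Mui}:
\begin{itemize}
\item The maps $x\mapsto AxA^\top$ and $x\mapsto x^{-1}$ have Jacobians $|A|^{2\rho}$ and $|x|^{-2\rho}$. Inversion reverses the order on positive definite matrices.
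\item For $x,x'>0$, the geometric mean $x\#x'$ is the unique positive definite solution $g$ of $gx^{-1}g=x'$. It is symmetric in $x,x'$.
\item For $\alpha,\gamma>\rho-1$, the matrix beta law has density proportional to $|B|^{\alpha-\rho}|1-B|^{\gamma-\rho}$ on $\{0<B<1\}$.
\end{itemize}

\begin{definition}
Let $0<B_{ij}<1$. For $x<x'$ put $x\star_Bx'=x+(x'-x)^{1/2}B(x'-x)^{1/2}$. Replace \eqref{eq:up} and \eqref{eq:low} by
\[
\nu_m=\kk_{m-1}\star_B\mu_m,\qquad(1-\nu_m)^{-1}=(1-\kk_{m-1})^{-1}\star_B(1-\lambda_m)^{-1}.
\]
Replace \eqref{eq:reflection} by
\[
\theta_c(\nu_c)=g\,\theta_c(\kk_c)^{-1}g,\qquad g=\theta_c(\lambda_c)\#\theta_c(\mu_c),\qquad
\theta_c(x)=(x-\kk_{c-1})^{-1}-(\nu_{c+1}-\kk_{c-1})^{-1}.
\]
Define $\mathcal Z_\varpi$ using the matrix order. Define $W_\varpi$ using $[x,x']=|\det(x-x')|$, with the same exceptions as before, and with the constant $1$ in each exponent replaced by $\rho$.
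\end{definition}

For $n=1$ this is Definition \ref{def:rule}.

\begin{theorem}\label{thm:matrix}
The matrix rule is a diffeomorphism from $\{0<B<1\}^{D(\varpi)}$ onto $\mathcal Z_\varpi$, and
\[
\prod_{(i,j)\in D(\varpi)}|B_{ij}|^{X_i+Y_j-\rho}\,|1-B_{ij}|^{\gamma_{ij}-\rho}\,dB_{ij}=W_\varpi\,dz.
\]
In particular, independent matrix beta variables with parameters $(X_i+Y_j,\gamma_{ij})$ are mapped to the probability measure with density proportional to $W_\varpi$.
\end{theorem}

\begin{proof}
The map $B\mapsto x\star_Bx'$ is a bijection onto the order interval between $x$ and $x'$. The map $\theta_c$ is an order-reversing bijection from the interval between $\kk_{c-1}$ and $\nu_{c+1}$ onto the positive cone. The map $u\mapsto gu^{-1}g$ is an order-reversing involution of the cone which swaps $\theta_c(\lambda_c)$ and $\theta_c(\mu_c)$. These are the only order properties used in Lemma \ref{lem:bij}, so the bijection carries over.

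In the insertion step, $|B|$ and $|1-B|$ are given by the scalar formulas, such as \eqref{eq:lowsub}, with each difference replaced by its determinant. The Jacobian is the $\rho$-th power of the scalar expression, read in the same way. This gives Lemma \ref{lem:ins}.

It remains to prove Lemma \ref{lem:refl}. Write $p=\kk_{c-1}$, $P=\nu_{c+1}$ and $\theta=\theta_c$. Let $u,v,\lambda',\mu'$ be the images of $\kk_c,\nu_c,\lambda_c,\mu_c$ under $\theta$. We have
\[
|x-x'|=|\theta(x)-\theta(x')|\,|x-p|\,|x'-p|,\qquad dx=|x-p|^{2\rho}\,d\theta(x),\qquad\theta(P)=0.
\]
Substitute these into $K_cC_c\,d\kk_c$ and $C_{c-1}K'_c\,d\nu_c$. The powers of $|\kk_c-p|$ and of $|\nu_c-p|$ cancel. Remove the common factor $(|\lambda_c-p|\,|\mu_c-p|)^{a+b-2\rho}|P-p|^{X+Y-\rho}$. The two measures become
\begin{gather*}
|u|^{X+Y-\rho}\,|u-\mu'|^{a-X-\rho}\,|u-\lambda'|^{b-Y-\rho}\,du,\\
|v|^{\rho-a-b}\,|v-\lambda'|^{a-X-\rho}\,|v-\mu'|^{b-Y-\rho}\,|\lambda'|^{b+X-\rho}\,|\mu'|^{a+Y-\rho}\,dv.
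\end{gather*}
They are equal, since $v=gu^{-1}g$ and $|g|^2=|\lambda'||\mu'|$ imply
\[
|v|=\frac{|\lambda'||\mu'|}{|u|},\quad
|v-\lambda'|=\frac{|\lambda'||u-\mu'|}{|u|},\quad
|v-\mu'|=\frac{|\mu'||u-\lambda'|}{|u|},\quad
dv=\Bigl(\frac{|\lambda'||\mu'|}{|u|^2}\Bigr)^{\rho}du.
\]
The induction of Theorem \ref{thm:main} finishes the proof.
\end{proof}

\section{Desired properties and further directions}\label{sec:further}

We close with three problems that are not solved here.

\subsection{The discrete level}

Section 10.3 of \cite{MP} also asks for RSK-like sampling of spin $q$-Whittaker processes, extending \cite{MatP}. Our correspondence lives only in the limit $q\to1$. A discrete version would replace the involution of Lemma \ref{lem:refl} by a Markov kernel, and we do not know a natural one.

\subsection{Asymptotics}

We expect the curves $\mathcal L_k$ to converge to the Airy line ensemble in the large deviation regime of the walk. Theorem \ref{thm:iid} supplies a Gibbs property for this purpose. The increments of the curves are supported on a half-line, so an approach along the lines of \cite{DW} would have to be adapted. We prove no such limit.

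\subsection{Path formulas for matrices}

The matrix rule involves square roots, and the argument of Section \ref{sec:greene} does not apply to it. It would be interesting to find a noncommutative counterpart of Theorem \ref{thm:greene}.

\end{document}
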